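\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\NE}{\overline{\rm NE}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Sing}{{\rm Sing}\,}

\title[Extremal rays and rationally connected fibrations]{On extremal rays of projective manifolds and the maximal rationally connected fibration}
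\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all but finitely many $K$-negative extremal rays of a complex projective manifold come from extremal rays of a general fiber of its maximal rationally connected fibration. The proof rests on two positivity properties shared by all but finitely many rays, one for pseudo-effective divisors and one for relative canonical classes. No conjecture of the minimal model program is assumed.
\end{abstract}

\maketitle

\section{Introduction}\label{sect1}

All varieties are defined over $\C$, and $X$ denotes a smooth projective variety of dimension $n$. A {\it Mori ray} of $X$ is a $K_X$-negative extremal ray of the closed cone of curves $\NE(X)$. {\it Almost every} Mori ray means every Mori ray outside a finite set. The main results are Theorems \ref{main1} and \ref{main2}.

\medskip

By Mori's cone theorem \cite{Mo82}, the Mori rays can accumulate only on the hyperplane $K_X^{\perp}$. They do accumulate on the blow-up $S$ of $\BP^2$ at nine very general points, and hence on any product $S \times B$. In this example the rational surface is responsible for the infinitude of rays.

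Every $X$ has a canonical rationally connected part, namely the general fiber of its maximal rationally connected (MRC) fibration \cite{Ca92}, \cite{KoMM92}. The base of this fibration is not uniruled \cite{GHS03}. So we ask:

\begin{question}\label{ques1}
Does almost every Mori ray of $X$ come from the general fiber of the MRC fibration of $X$?
\end{question}

This extends to all projective manifolds a problem of Kawamata, Matsuda and Matsuki \cite[Problem 4-2-5]{KMM87}. They asked, allowing singularities and a boundary, whether non-negative Kodaira dimension forces the number of negative extremal rays to be finite. For manifolds, that hypothesis implies that the fiber in Question \ref{ques1} is a point.

Finiteness follows from the cone theorem for varieties of general type, and from the classification in \cite{Mo82} for smooth threefolds with $\kappa \ge 0$. It fails for klt pairs by an example of Uehara (see the introduction of \cite{Le18}), and for terminal threefolds by an example of Lesieutre \cite{Le18}. In arbitrary dimension, the closest earlier result is that of Wi\'sniewski \cite[Corollary 1.2, Proposition 3.1]{Wi98}: the contraction of almost every Mori ray of $X$ is semismall.

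\begin{definition}\label{def1}
A {\it fibration} on $X$ is a smooth proper surjective morphism $\pi : X^0 \to B$ with connected fibers, from a dense open subset $X^0 \subset X$ to a smooth variety $B$. We write $X_b := \pi^{-1}(b)$.
\begin{enumerate}
\item A Mori ray $R$ is {\it vertical} if, for every $b \in B$, the fiber $X_b$ contains a curve whose class spans $R$.
\item Let $\sF \subset T_X$ be the saturated subsheaf extending $T_{X^0/B}$. We set $K_{\sF} := -c_1(\sF)$.
\end{enumerate}
\end{definition}

After shrinking its base, the MRC fibration is a fibration in this sense. Our first theorem answers Question \ref{ques1} affirmatively.

\begin{theorem}\label{main1}
Let $\pi : X^0 \to B$ be a fibration on $X$ such that $B$ is not uniruled, for instance the MRC fibration. Then almost every Mori ray of $X$ is vertical. Each vertical ray is, for every $b \in B$, the image of a Mori ray of $X_b$ under $N_1(X_b) \to N_1(X)$.
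\end{theorem}

\begin{remark}\label{rem1}
\begin{enumerate}
\item The map $\pi$ need not extend to a morphism on $X$. The base may contain a Zariski dense set of rational curves, and we do not assume that it has a pluricanonical form.
\item Finitely many exceptions must be allowed, as one sees by blowing up a point of $X$.
\item Smoothness cannot be weakened to terminal singularities, because the threefold of \cite{Le18} is not uniruled.
\end{enumerate}
\end{remark}

We deduce Theorem \ref{main1} from our second theorem, which is non-trivial also for rationally connected $X$.

\begin{theorem}\label{main2}
\begin{enumerate}
\item Let $D$ be a pseudo-effective Cartier divisor on $X$. Then $D \cdot R \ge 0$ for almost every Mori ray $R$.
\item Let $\pi : X^0 \to B$ be any fibration on $X$. Then almost every Mori ray $R$ is vertical or satisfies $K_{\sF} \cdot R \ge 0$.
\end{enumerate}
\end{theorem}

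\begin{corollary}\label{cor1}
Let $F$ be a general fiber of the MRC fibration of $X$.
\begin{enumerate}
\item Every accumulation ray of the Mori rays of $X$ lies in the closed cone of movable curves.
\item If $F$ has only finitely many Mori rays, then so does $X$. This applies if $X$ is not uniruled, if $\rho(F) \le 2$, or if $-K_F$ is big.
\item A subgroup of finite index in $\Aut(X)$ descends through the contraction of every Mori ray which is not vertical for the MRC fibration.
\end{enumerate}
\end{corollary}

\begin{remark}\label{rem2}
The proofs build on three earlier ideas. In Section \ref{sect3} we detect rays as linear factors of a hard Lefschetz determinant. This is Wi\'sniewski's method \cite{Wi98} (see also \cite{dCM02}), which we apply to the fibers of $\pi$ and to the intersection cohomology of singular subvarieties. Section \ref{sect4} adapts the vanishing argument in Kawamata's bound for the length of an extremal ray \cite{Ka91}. In Section \ref{sect5} we deform curves along a foliation, as Miyaoka did \cite{Mi87}. There our curves may pass through the singularities of the foliation.
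\end{remark}

Theorem \ref{main2} is proved in Sections \ref{sect4} and \ref{sect5}. Theorem \ref{main1} and Corollary \ref{cor1} are proved in Section \ref{sect6}.

\section{Preliminaries on extremal rays}\label{sect2}

We refer to \cite{KMM87} for the contraction theorem and to \cite{Ko96} for deformations of rational curves.

\subsection{Contractions and fiber products}

For a Mori ray $R$, we denote its contraction by $\varphi : X \to Y$, omitting $R$ from the notation. The variety $Y$ is projective, and a curve is contracted exactly when its class is in $R$. We have $\varphi^*N^1(Y)_{\Q} = R^{\perp} \subset N^1(X)_{\Q}$, and every divisor which is positive on $R$ is $\varphi$-ample.

Let $S, S' \subset X$ be closed subsets. For $k, k' \ge 0$, let $Y_{k,k'}$ be the constructible set of points of $Y$ over which the fibers of $\varphi|_S$ and $\varphi|_{S'}$ have dimensions $k$ and $k'$. With the convention $\dim \emptyset = -\infty$, we have
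\begin{equation}\label{eq21}
\dim (S \times_Y S') = \max_{k,k'}\, (\dim Y_{k,k'} + k + k').
\end{equation}
Moreover, $\dim Y_{k,k'} + 2k \le \dim (S \times_Y S)$, and similarly for $S'$. Hence
\begin{equation}\label{eq22}
2 \dim (S \times_Y S') \le \dim (S \times_Y S) + \dim (S' \times_Y S').
\end{equation}
We also have
\begin{equation}\label{eq23}
\dim (S \times_Y S) = \max_T\, (2\dim T - \dim \varphi(T)),
\end{equation}
where $T$ runs through the irreducible closed subsets of $S$. Indeed, the inequality $\ge$ follows from $T \times_Y T \subset S \times_Y S$. For the other one, put $S' = S$ in (\ref{eq21}) and take for $T$ a component of maximal dimension of the closure of $S \cap \varphi^{-1}(Y_{k,k})$.

\begin{lemma}\label{lem21}
Let $\pi : X^0 \to B$ be a fibration. The set of $b \in B$ such that $X_b$ contains a curve with class in $R$ is closed. In particular, verticality is not affected by shrinking $B$.
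\end{lemma}

\begin{proof}
This set is the image, under the proper map $\pi$, of the closed locus where $(\varphi, \pi) : X^0 \to Y \times B$ is not quasi-finite.
\end{proof}

\subsection{Minimal curves}

A Mori ray $R$ contains classes of rational curves. We call those of least anticanonical degree the {\it minimal curves} of $R$. They all have the same numerical class. Let $H_R \subset \Hom(\BP^1, X)$ be the open and closed subscheme of maps $f$ such that $f_*[\BP^1]$ is this class. It is of finite type. By minimality, each $f \in H_R$ is the normalization of a minimal curve. By \cite[II.1]{Ko96}, every irreducible component $M$ of $H_R$ satisfies
\begin{equation}\label{eq24}
\dim M \ge n - K_X \cdot f_*[\BP^1] \ge n+1 .
\end{equation}

The following lemma is the standard argument behind the Ionescu--Wi\'sniewski inequality (cf.\ \cite[Section 3]{Wi98}).

\begin{lemma}\label{lem22}
\begin{enumerate}
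\item Two distinct points of $X$ lie on at most finitely many minimal curves of $R$.
\item Let $M \subset H_R$ be a non-empty locally closed subset, stable under the automorphisms of $\BP^1$ fixing $0$. Then
$$\Gamma_M := \{(f(0), f(\infty)) \mid f \in M,\ f(0) \ne f(\infty)\} \subset X \times_Y X$$
has dimension at least $\dim M - 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails, then bend-and-break produces a reducible or non-reduced effective cycle with rational components, numerically equivalent to a minimal curve. As $R$ is extremal, these components have classes in $R$. This contradicts minimality.

The stabilizer of $0$ is connected, so it preserves each component of $M$. Thus $f(0) \ne f(\infty)$ on a dense open subset of $M$. On this subset, by (1), each fiber of $f \mapsto (f(0), f(\infty))$ consists of finitely many orbits of the one-dimensional group fixing $0$ and $\infty$. This proves (2).
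\end{proof}

\section{Lefschetz determinants and the position of minimal curves}\label{sect3}

The aim of this section is Theorem \ref{thm31} and its consequence, Proposition \ref{prop33}. The case $S = X$ of Theorem \ref{thm31} (1) is Wi\'sniewski's theorem.

\begin{theorem}\label{thm31}
\begin{enumerate}
\item Let $S \subset X$ be a closed subset. Then $\dim (S \times_Y S) \le \dim S$ for almost every Mori ray.
\item Let $\pi : X^0 \to B$ be a fibration of relative dimension $r$. Then almost every Mori ray satisfies
\begin{equation}\label{eq31}
\dim (X_b \times_Y X_{b'}) \le r \quad \text{for all } b, b' \in B.
\end{equation}
\end{enumerate}
\end{theorem}

Let $W \subset X$ be an irreducible closed subvariety of dimension $w$. Its rational intersection cohomology $IH^*(W)$ is a module over $H^*(W, \Q)$, so $N^1(X)_{\Q} \subset H^2(X, \Q)$ acts on it. After choosing bases, we set
$$\delta_W(x) := \prod_{m=1}^{w} \det \left( x^m : IH^{w-m}(W) \to IH^{w+m}(W) \right).$$
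This is a polynomial function on $N^1(X)_{\Q}$. By the hard Lefschetz theorem \cite[Th\'eor\`eme 6.2.10]{BBD82}, it does not vanish at an ample class. In particular, $\delta_W \ne 0$.

\begin{lemma}\label{lem32}
Let $R$ be a Mori ray. Suppose that there is an irreducible closed subset $T \subset W$ such that $T \not\subset \Sing W$ and $2\dim T - \dim \varphi(T) > w$. Then $\delta_W$ vanishes on $R^{\perp}$.
\end{lemma}

\begin{proof}
Put $t := \dim T$ and $m := 2t - w$. Then $\dim \varphi(T) < m \le w$. We lift the class of $T$ to intersection cohomology (cf.\ \cite{BBFGK95}).

Let $\nu : \tilde{W} \to W$ be a projective resolution which is an isomorphism over $W_{\rm reg}$, and let $\tilde{T}$ be the strict transform of $T$. By the decomposition theorem \cite[Th\'eor\`eme 6.2.5]{BBD82}, the complex $IC_W[-w]$ is a direct summand of $R\nu_*\Q_{\tilde{W}}$. Let $p$ be a projector onto it. Then $p$ is the identity over $W_{\rm reg}$. It acts $H^*(W, \Q)$-linearly on $H^*(\tilde{W}, \Q)$, with image isomorphic to $IH^*(W)$ as a module. Set
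$$u := p[\tilde{T}] \in IH^{2w-2t}(W) = IH^{w-m}(W).$$

We show that $u \ne 0$. The projector also acts on
$$H^{2w-2t}_{\nu^{-1}(T)}(\tilde{W}, \Q) \simeq H_{2t}(\nu^{-1}(T), \Q),$$
compatibly with forgetting supports and with restriction over $W_{\rm reg}$. Hence the Poincar\'e dual of $u$ comes from a class $u' \in H_{2t}(\nu^{-1}(T), \Q)$ which restricts to the Borel--Moore fundamental class of $T \cap W_{\rm reg}$. As $H_{2t}(T, \Q) = \Q[T]$, it follows that $\nu_*u' = [T]$. This class is non-zero in $H_{2t}(W, \Q)$, since $W$ is projective. Thus $u \ne 0$.

Let $x \in R^{\perp}$. Then $x^m|_T$ is pulled back from $H^{2m}(\varphi(T), \Q) = 0$. Therefore $\nu^*x^m \cup [\tilde{T}] = 0$. Applying $p$, we obtain $x^m u = 0$, and so $\delta_W(x) = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm31}]
The cone $\NE(X)$ contains no line, so distinct Mori rays define distinct hyperplanes $R^{\perp}$. A non-zero polynomial vanishes on only finitely many hyperplanes.

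We prove (1) by induction on $\dim S$. It is clear if $\dim S \le 0$. Let $S_1$ be the union of the singular loci of the irreducible components of $S$. Suppose that $\dim (S \times_Y S) > \dim S$ for a ray $R$. By (\ref{eq23}), some irreducible closed $T \subset S$ satisfies $2\dim T - \dim \varphi(T) > \dim S$. If $T \subset S_1$, then $\dim (S_1 \times_Y S_1) > \dim S_1$, and by induction this happens for only finitely many $R$. Otherwise Lemma \ref{lem32} applies to a component $W$ of $S$ containing $T$. Then $R^{\perp}$ is one of the finitely many hyperplanes on which $\delta_W$ vanishes. This proves (1).

For (2), note that $X_b$ is smooth, so that $IH^*(X_b) = H^*(X_b, \Q)$. These rings form a local system on the connected variety $B$, and the restrictions of classes on $X$ are flat sections of it. Hence $\delta_{X_b}$ is independent of $b$ up to a non-zero scalar. By Lemma \ref{lem32} and (\ref{eq23}), outside one finite set of rays we have $\dim (X_b \times_Y X_b) \le r$ for all $b \in B$. Now (\ref{eq31}) follows from (\ref{eq22}).
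\end{proof}

\begin{proposition}\label{prop33}
Let $S \subsetneq X$ be a closed subset, and let $\Sigma \subset X$ be a closed subset of codimension at least $3$. Then almost every Mori ray has a minimal curve $C$ with $C \not\subset S$ and $C \cap \Sigma = \emptyset$.
\end{proposition}

\begin{proof}
Discard the rays for which the inequality of Theorem \ref{thm31} (1) fails for one of $S$, $\Sigma$, $X$. Let $R$ be any other Mori ray, and let $M$ be an irreducible component of $H_R$. It is stable under $\Aut(\BP^1)$. The conditions $f(\BP^1) \subset S$ and $f(\BP^1) \cap \Sigma \ne \emptyset$ are closed on $M$. So it suffices to show that neither holds on all of $M$.

If the first one does, then $\Gamma_M \subset S \times_Y S$. By Lemma \ref{lem22} and (\ref{eq24}), we get $n \le \dim \Gamma_M \le \dim S$, which is absurd.

If the second one does, then $\{(f, t) \in M \times \BP^1 \mid f(t) \in \Sigma\}$ has dimension at least $n+1$. The group $\Aut(\BP^1)$ permutes its fibers over $\BP^1$ transitively. Thus $M' := \{f \in M \mid f(0) \in \Sigma\}$ has dimension at least $n$. Lemma \ref{lem22} and (\ref{eq22}) give
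$$n - 1 \le \dim \Gamma_{M'} \le \dim (\Sigma \times_Y X) \le \frac{(n-3) + n}{2},$$
again a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main2} (1)}\label{sect4}

As $D$ is pseudo-effective, $\sO_X(D)$ has a singular Hermitian metric $h$ with semipositive curvature current. The multiplier ideals $\sI(h^j)$, $j \ge 1$, form a decreasing sequence of non-zero coherent ideal sheaves (see \cite{De12}). Let $S \subsetneq X$ be the zero set of $\sI(h^{n+1})$. It does not depend on any ray.

\begin{lemma}\label{lem41}
Let $R$ be a Mori ray with $D \cdot R < 0$, and let $y \in Y$ be a point with $k := \dim \varphi^{-1}(y) \ge 1$. Then every $k$-dimensional irreducible component $Z$ of $\varphi^{-1}(y)$ is contained in $S$.
\end{lemma}

\begin{proof}
For $0 \le j \le n$, set
$$L_j := \sO_X(K_X + jD), \qquad \sG_j := L_j \otimes \sI(h^{j+1}).$$
The divisor $-D$ is $\varphi$-ample, so $\varphi^*A - D$ is ample for every sufficiently ample divisor $A$ on $Y$. Since
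$$jD + \varphi^*A = (j+1)D + (\varphi^*A - D),$$
Nadel's vanishing theorem \cite{De12} gives $H^i(X, \sG_j(\varphi^*A)) = 0$ for $i > 0$. By Serre's theorems and the Leray spectral sequence, $R^i\varphi_*\sG_j = 0$ for $i > 0$.

Give $Z$ its reduced structure and suppose that $Z \not\subset S$. Let $\sG_j'$ be the image of $\sG_j \to L_j|_Z$. The stalk at $y$ of $R^{k+1}\varphi_*$ of any coherent sheaf is zero. Hence $(R^k\varphi_*\sG_j)_y$ surjects onto $H^k(Z, \sG_j')$, and the latter group vanishes. The quotient $(L_j|_Z)/\sG_j'$ is supported on $Z \cap S$, which has dimension less than $k$. Thus $H^k(Z, L_j|_Z) = 0$.

Let $\mu : \tilde{Z} \to Z$ be a projective resolution. The cokernel of $\sO_Z \to \mu_*\sO_{\tilde{Z}}$ has support of dimension less than $k$. For $i > 0$, the sheaf $R^i\mu_*\sO_{\tilde{Z}}$ has support of dimension less than $k - i$. By the Leray spectral sequence, $H^k(\tilde{Z}, \mu^*L_j) = 0$.

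Both $-K_X|_Z$ and $-D|_Z$ are ample, so $\mu^*L_j^{-1}$ is nef and big. By the Kawamata--Viehweg vanishing theorem, $H^i(\tilde{Z}, \mu^*L_j) = 0$ also for $i < k$. Hence
$$\chi(\tilde{Z}, \mu^*L_j) = 0 \qquad (0 \le j \le n).$$
However, the left side is a polynomial in $j$ of degree $k \le n$, with leading coefficient $(D^k \cdot Z)/k! \ne 0$. It cannot have $n+1$ roots.
\end{proof}

Let $R$ be a Mori ray with $D \cdot R < 0$, and put $Y_k := \{y \in Y \mid \dim \varphi^{-1}(y) = k\}$. By Lemma \ref{lem22} and (\ref{eq24}), the complement of the diagonal in $X \times_Y X$ has dimension at least $n$. The fibers of $\varphi$ are connected, so this complement lies over $\bigcup_{k \ge 1} Y_k$. Hence $\dim Y_k + 2k \ge n$ for some $k \ge 1$.

By Lemma \ref{lem41}, the fibers of $\varphi|_S$ over $Y_k$ have dimension $k$. Therefore
$$\dim (S \times_Y S) \ge \dim Y_k + 2k \ge n > \dim S.$$
By Theorem \ref{thm31} (1), there are only finitely many such $R$. This proves Theorem \ref{main2} (1).

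\section{Proof of Theorem \ref{main2} (2)}\label{sect5}

Let $r$ be the relative dimension of $\pi$. The sheaf $\sF$ is saturated in $T_X$, hence reflexive. So the locus $\Sigma$ where $\sF$ is not locally free has codimension at least $3$. It is disjoint from $X^0$.

By Theorem \ref{thm31} (2), and by Proposition \ref{prop33} with $S = X \setminus X^0$, almost every Mori ray $R$ satisfies (\ref{eq31}) and has a minimal curve $C$ such that
$$C \cap X^0 \ne \emptyset, \qquad C \cap \Sigma = \emptyset.$$
Fix such $R$ and $C$, and let $f : \BP^1 \to X$ be the normalization of $C$. Theorem \ref{main2} (2) follows from the next two lemmas.

\begin{lemma}\label{lem51}
If $C$ lies in a fiber of $\pi$, then $R$ is vertical.
\end{lemma}

\begin{proof}
By Lemma \ref{lem21}, we may replace $B$ by an affine neighborhood of the point $\pi(C)$. Then every map $\BP^1 \to X^0$ has its image in a fiber. Let $M$ be an irreducible component through $f$ of the open subset $H_R \cap \Hom(\BP^1, X^0)$ of $H_R$. By (\ref{eq24}), $\dim M \ge n+1$.

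Each non-empty fiber $M_b$ of the natural map $M \to B$ is stable under $\Aut(\BP^1)$, and $\Gamma_{M_b} \subset X_b \times_Y X_b$. By Lemma \ref{lem22} and (\ref{eq31}), we have $\dim M_b \le r+1$. Hence the image of $M$ has dimension at least $n - r = \dim B$, and it is dense in $B$. We conclude by Lemma \ref{lem21}.
\end{proof}

\begin{lemma}\label{lem52}
If $C$ lies in no fiber of $\pi$, then $K_{\sF} \cdot C \ge 0$.
\end{lemma}

We use the following fact. Every complex variety $V$ has a projective resolution $\tau : \tilde{V} \to V$, which is an isomorphism over $V_{\rm reg}$, such that each vector field on an open subset $V' \subset V$ lifts to $\tau^{-1}(V')$. Indeed, derivations extend to the normalization \cite{Se66}, and vector fields on a normal variety lift to its functorial resolution \cite[Section 4]{GKK10}.

\begin{proof}[Proof of Lemma \ref{lem52}]
Put $U := f^{-1}(X^0)$ and $g := \pi \circ f : U \to B$. The fibers of $\pi$ are closed in $X$, so $g$ is not constant. Consider
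$$V^0 := \{(t, x) \in U \times X^0 \mid g(t) = \pi(x)\}.$$
It is smooth and proper over $U$, with connected fibers. So it is a smooth irreducible variety of dimension $r+1$, closed in $U \times X$. Let $V$ be its closure in $\BP^1 \times (X \setminus \Sigma)$, and take $\tau : \tilde{V} \to V$ as above. We denote the two projections by
$$q : \tilde{V} \to \BP^1, \qquad e : \tilde{V} \to X.$$
Then $q^{-1}(U) = V^0$.

The graph of $f$ lies in $V$, because $C$ avoids $\Sigma$. As $\tau$ is proper, the graph lifts to a section $\sigma : \BP^1 \to \tilde{V}$ of $q$. The differential $dq$ is surjective along a section. Thus
$$N := \ker (\sigma^*T_{\tilde{V}} \to T_{\BP^1})$$
is a vector bundle of rank $r$ on $\BP^1$, and the quotient $\sigma^*T_{\tilde{V}}/N$ is $T_{\BP^1}$.

\begin{claim}\label{cl53}
$\deg N \ge -K_{\sF} \cdot C$.
\end{claim}

\begin{proof}
Let $\xi$ be a section of $\sF$ on an open set $X' \subset X \setminus \Sigma$. The vector field $(0, \xi)$ on $\BP^1 \times X'$ is tangent to $V^0$. Since $V^0$ is dense in the reduced variety $V$, this vector field preserves the ideal of $V$. It therefore lifts to a vector field on $e^{-1}(X')$, which is killed by $dq$.

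The lift is unique, so it depends $\sO_X$-linearly on $\xi$. We obtain a homomorphism $e^*\sF \to \ker dq$. Pulling back by $\sigma$ gives a homomorphism $f^*\sF \to N$, which is an isomorphism over $U$. As $\sF$ is locally free along $C$, the source is a vector bundle of degree $-K_{\sF} \cdot C$. The claim follows.
\end{proof}

\begin{claim}\label{cl54}
$\deg N \le 0$.
\end{claim}

\begin{proof}
The variety $\tilde{V}$ is smooth and quasi-projective. So the dimension of $\Hom(\BP^1, \tilde{V})$ at $\sigma$ is at least
$$\chi(\sigma^*T_{\tilde{V}}) = \deg N + r + 3.$$
The sections of $q$ form the fiber of $\Hom(\BP^1, \tilde{V}) \to \Hom(\BP^1, \BP^1)$ over the identity, where the target has dimension $3$. Hence $\sigma$ belongs to an irreducible family $P$ of sections with $\dim P \ge \deg N + r$.

For $\sigma' \in P$, put $f' := e \circ \sigma'$. Then $f' \in H_R$, since $f'$ is a deformation of $f$. As $q^{-1}(U) = V^0$, we have $\pi \circ f' = g$ on $U$, and $f'$ determines $\sigma'$.

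Choose the coordinate on $\BP^1$ so that $0, \infty \in U$ and the points $b := g(0)$ and $b' := g(\infty)$ are distinct. Consider the morphism
$$P \to X_b \times_Y X_{b'}, \qquad \sigma' \mapsto (f'(0), f'(\infty)).$$
Its fibers are finite. Indeed, the points $f'(0)$ and $f'(\infty)$ are distinct, so by Lemma \ref{lem22} (1) they leave finitely many possibilities for the curve $f'(\BP^1)$. Two such maps $f'$ with the same image differ by some $a \in \Aut(\BP^1)$ with $g \circ a = g$ as rational maps. There are only finitely many such $a$, because $g$ is not constant.

By (\ref{eq31}), we conclude that $\deg N + r \le \dim P \le r$.
\end{proof}

Claims \ref{cl53} and \ref{cl54} give $K_{\sF} \cdot C \ge 0$.
\end{proof}

\section{Proof of Theorem \ref{main1} and Corollary \ref{cor1}}\label{sect6}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\bar{B}$ be a smooth projective model of $B$. As $\bar{B}$ is not uniruled, $K_{\bar{B}}$ is pseudo-effective \cite{BDPP13}. So is its pullback $\pi^*K_{\bar{B}}$ under the dominant rational map $\pi : X \dashrightarrow \bar{B}$.

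This map is a morphism outside a subset of codimension at least $2$. There its differential gives a homomorphism $\pi^*\Omega^1_{\bar{B}} \to (T_X/\sF)^{\vee}$, which is generically an isomorphism. Taking determinants, we see that
$$D := K_X - K_{\sF} = c_1((T_X/\sF)^{\vee})$$
is the sum of $\pi^*K_{\bar{B}}$ and an effective divisor. Hence $D$ is pseudo-effective.

By Theorem \ref{main2} (1), almost every Mori ray $R$ satisfies $D \cdot R \ge 0$, and therefore
$$K_{\sF} \cdot R = K_X \cdot R - D \cdot R < 0.$$
By Theorem \ref{main2} (2), almost every Mori ray is then vertical.

Let $R$ be vertical, and let $i : X_b \to X$ be the inclusion of a fiber. The map $i_*$ sends $\NE(X_b) \setminus \{0\}$ into $\NE(X) \setminus \{0\}$, as one sees by intersecting with an ample class. So $\NE(X_b) \cap i_*^{-1}(R)$ is a non-zero closed extremal face of $\NE(X_b)$, and $K_{X_b} = K_X|_{X_b}$ is negative on its non-zero elements. Any extremal ray of this face is a Mori ray of $X_b$ with image $R$.
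\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $\gamma \ne 0$ span an accumulation ray of the Mori rays. By Theorem \ref{main2} (1), $E \cdot \gamma \ge 0$ for every effective divisor $E$. The closed cone of movable curves is dual to the pseudo-effective cone \cite{BDPP13}, so (1) follows.

The first assertion of (2) is immediate from Theorem \ref{main1}. If $X$ is not uniruled, then $F$ is a point. If $\rho(F) \le 2$, then $\NE(F)$ has at most two extremal rays. Suppose that $-K_F$ is big and that $F$ has infinitely many Mori rays. By the cone theorem, they accumulate at a class $\gamma \ne 0$ with $K_F \cdot \gamma = 0$. By (1), applied to $F$, this class is movable. This is impossible, since a big divisor is positive on every non-zero movable class. This proves (2).

Finally, $\Aut(X)$ preserves the MRC fibration up to shrinking its base. By Lemma \ref{lem21}, it permutes the Mori rays which are not vertical. These form a finite set by Theorem \ref{main1}. The kernel of this permutation action has finite index, and it descends through the contraction of each such ray by the uniqueness of the contraction. This proves (3).
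\end{proof}

\end{document}
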